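\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true,linkcolor=magenta,citecolor=cyan]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{convention}[theorem]{Convention}
\newtheorem{construction}[theorem]{Construction}
\numberwithin{equation}{section}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Perf}{\mathrm{Perf}}
\newcommand{\qc}{\mathrm{qc}}
\newcommand{\coh}{\mathrm{coh}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
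\newcommand{\uHom}{\underline{\mathrm{Hom}}}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\Supp}{\mathrm{Supp}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\id}{\mathrm{id}}
\begin{document}

\title{Derived invariance of rational singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a projective variety with rational singularities over a field of characteristic zero. We show that every projective scheme derived equivalent to $X$ has rational singularities. More generally, a projective Cohen--Macaulay scheme of pure dimension $n$ has rational singularities if and only if its perfect complexes embed, by any fully faithful exact functor, into those of a smooth projective scheme of pure dimension $n$. In contrast, normality is not a derived invariant.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
Let $k$ be a field of characteristic zero and let $X$ be a projective variety over $k$. A basic problem is to decide which properties of the singularities of $X$ are determined by $D^b_\coh(X)$. When $X$ is Gorenstein and $\omega_X$ or $\omega_X^{-1}$ is ample, $X$ itself can be reconstructed. This was proved by Bondal and Orlov \cite{BO} in the smooth case and by Ballard \cite{Bal} in general. Without positivity, derived equivalent varieties need not be birational, and there is no evident way to compare their local rings. Smoothness is nevertheless preserved. Hern\'andez Ruip\'erez, L\'opez Mart\'in and Sancho de Salas \cite{HLS} showed that the Cohen--Macaulay and Gorenstein conditions are preserved too, under mild hypotheses on the partner. For rational singularities the question has, to our knowledge, remained open. We answer it here.

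\begin{theorem}[Theorem \ref{thm.invariance}]\label{intro.invariance}
Let $X$ be a projective variety with rational singularities over $k$, and let $Y$ be a projective $k$-scheme. Suppose that there is a $k$-linear exact equivalence
$$D^b_\coh(Y)\simeq D^b_\coh(X)\qquad\text{or}\qquad \Perf(Y)\simeq\Perf(X).$$
Then $Y$ has rational singularities. If $X$ has Gorenstein canonical singularities, then so does $Y$.
\end{theorem}

We do not assume that $Y$ is reduced. Regularity and the Cohen--Macaulay and Gorenstein conditions are homological properties of local rings. Rationality is of a different kind, because its definition involves a second scheme.

\begin{definition}
A $k$-scheme $Y$ has \emph{rational singularities} if it is normal and $\cO_Y\to Rg_*\cO_{Y'}$ is an isomorphism for some, equivalently every, resolution $g:Y'\to Y$.
\end{definition}

For normal $Y$, this says that $Lg^*:\Perf(Y)\to\Perf(Y')$ is fully faithful. Such an embedding is the model for the categorical resolutions of Kuznetsov \cite{Kuz} and Lunts \cite{Lun}. However, the existence of an embedding into a smooth category says nothing about $Y$. Kuznetsov and Lunts \cite{KL} constructed categorical resolutions of all singularities in characteristic zero. Orlov \cite{Orl16} deduced that for every projective $Y$, the category $\Perf(Y)$ embeds into the derived category of a smooth projective variety. Our second result shows that rationality reappears as soon as the dimension of this variety is prescribed.

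\begin{theorem}[Theorem \ref{thm.embedding}]\label{intro.embedding}
Let $Y$ be a projective Cohen--Macaulay $k$-scheme of pure dimension $n$. The following are equivalent.
\begin{enumerate}
\item $Y$ has rational singularities.
\item There is a fully faithful $k$-linear exact functor $\Perf(Y)\to\Perf(W)$, where $W$ is smooth and projective of pure dimension $n$.
\item There is a fully faithful $k$-linear exact functor $\Perf(Y)\to\Perf(X)$, where $X$ is projective of pure dimension $n$ and has rational singularities.
\end{enumerate}
\end{theorem}

In particular, if a projective Cohen--Macaulay variety $Y$ has a non-rational singularity, then no functor at all makes the derived category of a projective resolution of $Y$ into a categorical resolution.

\begin{remark}
The closest earlier results that we know are the splitting criterion of Kov\'acs \cite{Kov} and the theorem of Stafford and Van den Bergh \cite{SV} that a noncommutative crepant resolution forces rational singularities. In both, the smooth object lies over $Y$. In Theorem \ref{intro.embedding} there need not even be a dominant rational map $W\dashrightarrow Y$. For the related problem of the derived invariance of Hodge numbers of singular varieties, see Konovalov \cite{Kon}.
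\end{remark}

\begin{remark}
We prove both theorems without projectivity, for Fourier--Mukai functors whose kernels have support proper over both factors. Over a field of any characteristic, condition (2) of Theorem \ref{intro.embedding} implies that $Y$ is pseudo-rational in the sense of Lipman and Teissier \cite{LT}. That implication does not use resolution of singularities.
\end{remark}

Normality is part of the conclusion of Theorem \ref{intro.invariance}, but it cannot be transported on its own.

\begin{theorem}[Proposition \ref{prop.normality}]
There are integral projective local complete intersection surfaces $X$ and $Y$ over $k$ with $\Perf(X)\simeq\Perf(Y)$, such that $Y$ is normal and $X$ is not.
\end{theorem}

The idea behind Theorem \ref{intro.embedding} is to move the kernel of the functor to a resolution $g:Y'\to Y$. By Kempf's criterion, we must show that every local section $s$ of $\omega_Y$ extends to a regular form on $Y'$. Let $K$ be the kernel, a complex on $Y\times W$. To each morphism $\theta:K\to K\otimes\omega_W$ we attach a section of $\omega_Y$, called its residue. Full faithfulness implies that every $s$ is locally a residue. The derived pullback of $K$ to $Y'\times W$ is in general unbounded, so residues are not defined for it. But $\theta$ has degree zero, and hence acts on any truncation of this pullback. The residue of the truncated morphism is a regular form on $Y'$, and it agrees generically with $s$.

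\begin{remark}
The equality of dimensions is used exactly at the truncation step. If $\dim W=n+j$, the sections of $\omega_Y$ come from morphisms $K\to K\otimes\omega_W[j]$. Truncating the pullback of such a morphism gives
$$\tau^{\ge a}Lg^*K\to(\tau^{\ge a+j}Lg^*K)\otimes\omega_W[j].$$
For $j>0$ this involves two different complexes, and it has no residue.
\end{remark}

\subsection{Organization of the article}
Section 2 collects what we need about duality and kernels, and compares depths across an equivalence. Section 3 constructs the residue map and shows that residues lift to every modification. Section 4 proves the main theorems and ends with the example concerning normality.

\begin{convention}
From now on $k$ is an arbitrary field unless stated otherwise. Schemes are separated and of finite type over $k$, and products are taken over $k$. We view $D_\qc(Z)$ as a $k$-linear stable $\infty$-category. It has a compact generator, and its compact objects form $\Perf(Z)$ \cite[Theorem 3.1.1]{BV}. The functors $f^*$, $f_*$, $\otimes$ and $\uHom$ are derived, and $R^0f_*$ is the ordinary direct image. We write $\cH^i$ for cohomology sheaves, $\tau^{\ge a}$ for the canonical truncation, and $P^*$ for the dual of a perfect complex $P$.

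The projections from a product $Y\times X$ are always called $p:Y\times X\to Y$ and $q:Y\times X\to X$. The diagonal of $Y$ is $\Delta$. The dualizing complex of $Z$ is $\omega_Z^\bullet=(Z\to\Spec\,k)^!k$, and $\DD=\uHom(-,\omega_Z^\bullet)$.
\end{convention}

\section{Duality and Fourier--Mukai kernels}
\subsection{Recollection of Grothendieck duality}
We use the following standard facts, for which we refer to \cite{Lip} and \cite[Duality for Schemes]{Stacks}. All the isomorphisms are functorial and compatible with restriction to open subschemes (of the target, in the case of (D2)).

\begin{enumerate}
\item[(D1)] The functor $\DD$ is an involution of $D_\coh(Z)$. It exchanges $D^-_\coh$ and $D^+_\coh$, and it preserves $D^b_\coh$ and supports. We have $\DD(A\otimes B)\simeq\uHom(A,\DD B)$.
\item[(D2)] Let $f:Z'\to Z$ be a morphism, and let $A\in D^-_\coh(Z')$ be supported on a closed subset that is proper over $Z$. Then $f_*A\in D^-_\coh(Z)$, and $\uHom(f_*A,B)\simeq f_*\uHom(A,f^!B)$ for $B\in D^b_\coh(Z)$. In particular $\DD f_*A\simeq f_*\DD A$.
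\item[(D3)] On $Y\times X$ we have $q^!\cO_X\simeq p^*\omega_Y^\bullet$. For bounded coherent complexes $A$ on $Y$ and $B$ on $X$, we have $\DD(A\boxtimes B)\simeq\DD A\boxtimes\DD B$.
\item[(D4)] For a closed immersion $i$ we have $i^!\simeq\DD i^*\DD$ on $D^b_\coh$. If $i$ is regular of codimension $c$ with normal bundle $N$, then $i^!\simeq i^*(-)\otimes\det N[-c]$.
\end{enumerate}

Fix an integer $n\ge0$. If $\dim Y\le n$, then $\omega_Y^\bullet$ lies in degrees $\ge-n$, and we put
$$\omega_Y=\cH^{-n}(\omega_Y^\bullet).$$
A coherent sheaf $F$ with support of dimension $<n$ satisfies $\cH^{-n}(\DD F)=0$, so it has no nonzero map to $\omega_Y$. Hence \emph{a local section of $\omega_Y$ that vanishes outside a closed subset of dimension $<n$ is zero}.

\begin{definition}
Let $\dim Y\le n$. A \emph{modification} of $Y$ is a proper morphism $g:Y'\to Y$ with $\dim Y'\le n$ that is an isomorphism over the complement of a closed subset of dimension $<n$. Its \emph{trace}
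$$\Tr_g:R^0g_*\omega_{Y'}\to\omega_Y$$
is obtained by applying $\cH^{-n}\DD$ to $\cO_Y\to g_*\cO_{Y'}$.
\end{definition}

Neither $Y$ nor $Y'$ is required to be reduced. Over the open set where $g$ is an isomorphism, $\Tr_g$ is the canonical identification.

\begin{proposition}[{Kempf, see \cite[Theorem 5.10]{KM}}]\label{prop.kempf}
Let $k$ have characteristic zero, let $Y$ be normal of pure dimension $n$, and let $g:Y'\to Y$ be a resolution. Then $Y$ has rational singularities if and only if $Y$ is Cohen--Macaulay and the injective map $\Tr_g$ is surjective.
\end{proposition}

\subsection{Kernels and their adjoints}
For $K\in D_\qc(Y\times X)$ put
$$\Phi_K=q_*(K\otimes p^*(-)):D_\qc(Y)\to D_\qc(X).$$
The assignment $K\mapsto\Phi_K$ is an equivalence from $D_\qc(Y\times X)$ to the $\infty$-category of $k$-linear colimit-preserving functors, by \cite[Theorem 8.9]{Toe} and \cite[Theorem 1.2]{BFN}. We refer to this as \emph{uniqueness of kernels}. Composition of functors corresponds to convolution, and the identity corresponds to $\Delta_*\cO_Y$.

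\begin{definition}
A \emph{proper kernel} is an object $K\in D^b_\coh(Y\times X)$ whose support is proper over both $Y$ and $X$, and such that $\Phi_K$ maps $\Perf(Y)$ into $\Perf(X)$.
\end{definition}

For projective schemes, the following result of Lunts and Orlov reduces us to such kernels.

\begin{proposition}[{\cite[Corollary 9.13]{LO}}]\label{prop.LO}
Let $X$ and $Y$ be projective, and let $F:\Perf(Y)\to\Perf(X)$ be a fully faithful $k$-linear exact functor of triangulated categories. Then there is $K\in D^b_\coh(Y\times X)$ such that $\Phi_K$ is fully faithful on $\Perf(Y)$ and $\Phi_K(P)\simeq F(P)$ for every $P\in\Perf(Y)$.
\end{proposition}

For $K\in D^b_\coh(Y\times X)$ we write
$$K^\vee=\uHom(K,p^*\omega_Y^\bullet).$$

\begin{lemma}\label{lem.adjoint}
If $K$ is a proper kernel, the right adjoint of $\Phi_K$ is $G\mapsto p_*(K^\vee\otimes q^*G)$.
\end{lemma}
\begin{proof}
For $P\in\Perf(Y)$, (D2) and (D3) give $\Phi_K(P)^*\simeq q_*(K^\vee\otimes p^*P^*)$. Since $\Phi_K(P)$ is perfect, the projection formula gives
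$$R\Hom(\Phi_K(P),G)\simeq R\Gamma(Y\times X,K^\vee\otimes p^*P^*\otimes q^*G)\simeq R\Hom(P,p_*(K^\vee\otimes q^*G)),$$
naturally in $P$ and in $G\in D_\qc(X)$. This suffices, because $D_\qc(Y)$ is the ind-completion of $\Perf(Y)$.
\end{proof}

\begin{lemma}\label{lem.pullback}
Let $K$ be a proper kernel on $Y\times X$ and let $f:W\to X$ be proper. Then $L=(\id\times f)^*K$ is a proper kernel on $Y\times W$, and $\Phi_L\simeq f^*\Phi_K$.
\end{lemma}
\begin{proof}
The formula for $\Phi_L$ is base change, which applies because $q$ is flat. It shows that $\Phi_L$ preserves perfect complexes. The complex $L$ lies in $D^-_\coh$ and is supported on the preimage of $\Supp(K)$, which is proper over $Y$ and over $W$.

It remains to show that $L$ is bounded below. Let $G_Y$ and $G_W$ be compact generators on $Y$ and $W$. Then $G_Y\boxtimes G_W$ is a compact generator on $Y\times W$ \cite[Lemma 3.4.1]{BV}, and
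$$R\Hom(G_Y\boxtimes G_W,L)\simeq R\Hom(G_W,\Phi_L(G_Y^*))$$
is bounded. An object $L$ of $D_\qc$ is bounded below as soon as $\Ext^i(G,L)=0$ for a compact generator $G$ and all $i\ll0$ \cite[Derived Categories of Schemes, Detecting Boundedness]{Stacks}.
\end{proof}

\subsection{Comparison of depths}
The next proposition is a form of the result of \cite{HLS} quoted in the introduction. We include a proof because we need it for arbitrary $Y$. Comparing the two adjoints of an equivalence is a standard device, see \cite{Kaw}.

\begin{proposition}\label{prop.depth}
Let $K$ be a proper kernel on $Y\times X$ such that $\Phi_K$ is an equivalence. Then
\begin{equation}\label{eq.serre}
K\otimes p^*\omega_Y^\bullet\simeq K\otimes q^*\omega_X^\bullet .
\end{equation}
If $X$ is Cohen--Macaulay of pure dimension $n$, then so is $Y$. If $X$ is Gorenstein, then so is $Y$.
\end{proposition}
\begin{proof}
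By Lemma \ref{lem.adjoint} and uniqueness of kernels, $K^\vee$ is a two-sided inverse of $K$ for convolution. This property is unchanged when the two factors are exchanged. So $K$ also defines an equivalence $D_\qc(X)\to D_\qc(Y)$, whose inverse is defined by $K^\vee$. This equivalence preserves compact objects, so Lemma \ref{lem.adjoint} applies with the roles of $X$ and $Y$ reversed. We obtain
$$\uHom(K,p^*\omega_Y^\bullet)\simeq\uHom(K,q^*\omega_X^\bullet).$$
By (D3), $\DD$ exchanges $p^*\omega_Y^\bullet$ and $q^*\omega_X^\bullet$. By (D1), the two sides are therefore $\DD(K\otimes q^*\omega_X^\bullet)$ and $\DD(K\otimes p^*\omega_Y^\bullet)$. This proves \eqref{eq.serre}.

For $E\in D^-_\coh(Z)$ and a closed point $z\in Z$, put
$$P_z(E)=\sum_i\dim_{k(z)}H^{-i}(E\otimes k(z))\,t^i\in\mathbb{Z}((t)).$$
This series is multiplicative in $E$ and compatible with pullback. By Nakayama's lemma it is nonzero if $E_z\ne0$. Since $\DD(k(z)\otimes\omega_Z^\bullet)\simeq\uHom(k(z),\cO_Z)$ and $\DD k(z)\simeq k(z)$, we have
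$$P_z(\omega_Z^\bullet)=\sum_i\dim_{k(z)}\Ext^i_{\cO_{Z,z}}(k(z),\cO_{Z,z})\,t^i.$$
The order of this series is the depth of $\cO_{Z,z}$. The series is a polynomial if and only if $\cO_{Z,z}$ is Gorenstein.

Let $y\in Y$ be closed. As $\Phi_K(k(y))\neq0$, there is a closed point $z\in\Supp(K)$ over $y$. Put $x=q(z)$. Applying $P_z$ to \eqref{eq.serre} and cancelling $P_z(K)$ gives $P_y(\omega_Y^\bullet)=P_x(\omega_X^\bullet)$. This proves the Gorenstein assertion.

If $X$ is Cohen--Macaulay of pure dimension $n$, the same equality shows that $Y$ has depth $n$ at every closed point. The Cohen--Macaulay locus of $Y$ is open and contains the generic points. So each irreducible component of $Y$ contains a closed Cohen--Macaulay point lying on no other component, and hence has dimension $n$. Thus depth and dimension agree at every closed point of $Y$.
\end{proof}

\section{The residue map of a kernel}
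In this section $W$ is a smooth scheme of pure dimension $n$, and $Y$ is a scheme of dimension at most $n$. Let $\cK(Y)\subset D^b_\coh(Y\times W)$ be the full subcategory of complexes whose support is proper over $Y$. We do not require properness over $W$, so these complexes can be restricted to open subsets of $Y$.

\subsection{Convolution over a smooth scheme}
Let $S$ denote the pullback of the invertible complex $\omega_W[n]$ to any scheme over $W$. We have $\omega^\bullet_{Y\times W}\simeq p^*\omega_Y^\bullet\otimes S$. So for $K\in\cK(Y)$,
$$K^\vee\simeq\DD(K\otimes S)\in\cK(Y).$$
Let $r:Y\times Y\times W\to Y\times Y$ be the projection, and let
$$\delta:Y\times Y\times W\to(Y\times W)\times(Y\times W),\qquad (y_1,y_2,w)\mapsto((y_1,w),(y_2,w)).$$
The map $\delta$ is a flat base change of the diagonal of $W$. It is therefore a regular immersion of codimension $n$, and $\delta^!\simeq\delta^*(-)\otimes S^{-1}$.

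\begin{definition}
For $A,B\in\cK(Y)$, put $A\star B=r_*\delta^*(A\boxtimes B)$.
\end{definition}

The complex $\delta^*(A\boxtimes B)$ is bounded, because $\delta$ has finite Tor-dimension, and its support is proper over $Y\times Y$. Hence $A\star B\in D^b_\coh(Y\times Y)$.

\begin{lemma}\label{lem.diagonal}
For $K,L\in\cK(Y)$ there are isomorphisms
\begin{align}
\DD\Delta^*(K^\vee\star L)&\simeq p_*\uHom(L,K\otimes S),\label{eq.star}\\
\Delta^!(K^\vee\star L)&\simeq p_*\uHom(K,L).\label{eq.shriek}
\end{align}
They are functorial in $K$ and $L$ and compatible with restriction to open subsets of $Y$.
\end{lemma}
\begin{proof}
Let $A,B\in\cK(Y)$. As $r$ is flat, base change gives $\Delta^*(A\star B)\simeq p_*(A\otimes B)$. By (D1) and (D2),
\begin{equation}\label{eq.AB}
\DD\Delta^*(A\star B)\simeq p_*\uHom(A,\DD B)\simeq p_*\uHom(B,\DD A).
\end{equation}
Taking $A=K^\vee$ and $B=L$ gives \eqref{eq.star}. Next, (D2), (D4) and (D3) give
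$$\DD(A\star B)\simeq r_*\delta^!(\DD A\boxtimes\DD B)\simeq(\DD A\otimes S^{-1})\star\DD B.$$
In particular $\DD(K^\vee\star L)\simeq K\star\DD L$. By (D4) and \eqref{eq.AB},
$$\Delta^!(K^\vee\star L)\simeq\DD\Delta^*(K\star\DD L)\simeq p_*\uHom(K,L).$$
Each isomorphism used is functorial and compatible with restriction to open subsets of $Y$.
\end{proof}

\subsection{Residues of twisted endomorphisms}
For $K\in\cK(Y)$ consider the coherent sheaf
$$\cT_K=\cH^0\big(p_*\uHom(K,K\otimes q^*\omega_W)\big)=\cH^{-n}\big(p_*\uHom(K,K\otimes S)\big)$$
on $Y$. For $V\subset Y$ open, every morphism $K\to K\otimes q^*\omega_W$ in $D^b_\coh(V\times W)$ defines a section of $\cT_K$ over $V$. If $V$ is affine, every section arises in this way.

\begin{construction}\label{con.residue}
By \eqref{eq.shriek} and the adjunction between $\Delta_*$ and $\Delta^!$, there is a bijection
\begin{equation}\label{eq.yoneda}
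\Hom(K,L)\simeq\Hom(\Delta_*\cO_Y,K^\vee\star L),
\end{equation}
functorial in $L\in\cK(Y)$. Let $u_K:\Delta_*\cO_Y\to K^\vee\star K$ correspond to $\id_K$. Let $\iota:\cO_Y\to\Delta^*\Delta_*\cO_Y$ be the pullback of $\cO_{Y\times Y}\to\Delta_*\cO_Y$, and put
$$c_K=\Delta^*(u_K)\circ\iota:\cO_Y\to\Delta^*(K^\vee\star K).$$
By \eqref{eq.star}, the dual of $c_K$ is a morphism $p_*\uHom(K,K\otimes S)\to\omega_Y^\bullet$. The \emph{residue map} of $K$ is
$$\rho_K=\cH^{-n}(\DD c_K):\cT_K\to\omega_Y.$$
By Lemma \ref{lem.diagonal}, it is compatible with isomorphisms of $K$ and with restriction to open subsets of $Y$.
\end{construction}

\begin{remark}
The construction is modelled on the map that a kernel between smooth proper varieties induces on Hochschild homology, as described by C\u{a}ld\u{a}raru and Willerton \cite{CW}. We will not need a comparison with that map.
\end{remark}

\begin{proposition}\label{prop.surjective}
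Let $K\in\cK(Y)$. If $\Delta_*\cO_Y$ is a direct summand of $K^\vee\star K$, then $\rho_K$ is surjective.
\end{proposition}
\begin{proof}
Let $i:\Delta_*\cO_Y\to K^\vee\star K$ be a morphism with a left inverse, and let $e\in\Hom(K,K)$ correspond to $i$ under \eqref{eq.yoneda}. Functoriality in $L$ gives $i=(\id\star e)\circ u_K$. So $u_K$ has a left inverse. The counit $\Delta^*\Delta_*\cO_Y\to\cO_Y$ is a left inverse of $\iota$. Therefore $c_K$ has a left inverse, and $\rho_K$ has a right inverse.
\end{proof}

\subsection{Lifting residues to modifications}
The following proposition is the main step. It holds for every kernel, with no assumption on the associated functor.

\begin{proposition}\label{prop.lift}
Let $K\in\cK(Y)$ and let $g:Y'\to Y$ be a modification. Then the image of $\rho_K:\cT_K\to\omega_Y$ is contained in the image of $\Tr_g:R^0g_*\omega_{Y'}\to\omega_Y$.
\end{proposition}
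\begin{proof}
We may assume that $Y$ is affine. Then $\cT_K$ is generated by its global sections, and such a section is a morphism $\theta:K\to K\otimes q^*\omega_W$. Choose an integer $a$ such that $K$ lies in degrees $\ge a$, and put
$$K'=\tau^{\ge a}(g\times\id)^*K.$$
Since $(g\times\id)^*K$ lies in $D^-_\coh$, the complex $K'$ lies in $D^b_\coh(Y'\times W)$. Its support is a closed subset of the preimage of $\Supp(K)$, so it is proper over $Y'$. Thus $K'\in\cK(Y')$.

Truncation is a functor, and it commutes with tensoring by the line bundle $q^*\omega_W$. So we obtain a morphism
$$\theta'=\tau^{\ge a}(g\times\id)^*\theta:K'\to K'\otimes q^*\omega_W,$$
and with it a section $s'=\rho_{K'}(\theta')\in H^0(Y',\omega_{Y'})$.

Let $U\subset Y$ be an open set over which $g$ is an isomorphism, with $\dim(Y\setminus U)<n$, and identify $g^{-1}(U)$ with $U$. By the choice of $a$, the truncation has no effect over $U$. So the pairs $(K,\theta)$ and $(K',\theta')$ are isomorphic on $U\times W$. Since residues are compatible with restriction, $s'$ and $\rho_K(\theta)$ agree on $U$. The section $\Tr_g(s')-\rho_K(\theta)$ of $\omega_Y$ therefore vanishes on $U$, and so it is zero.
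\end{proof}

\section{Rational singularities and derived categories}
We now combine Propositions \ref{prop.surjective} and \ref{prop.lift} to prove the results of the introduction.

\subsection{Embeddings in equal dimension}

\begin{theorem}\label{thm.embedding}
Let $X$ be a scheme that admits a proper morphism $f:W\to X$ with $W$ smooth of pure dimension $n$ and $\cO_X\xrightarrow{\sim} f_*\cO_W$. Let $Y$ be a scheme of dimension $n$, and let $K$ be a proper kernel on $Y\times X$ such that $\Phi_K$ is fully faithful on $\Perf(Y)$.
\begin{enumerate}
\item For every modification $g$ of an open subscheme of $Y$, the map $\Tr_g$ is surjective.
\item If $Y$ is Cohen--Macaulay of pure dimension $n$, then $Y$ is normal. If moreover $k$ has characteristic zero, then $Y$ has rational singularities.
\end{enumerate}
\end{theorem}

A normal Cohen--Macaulay scheme satisfying (1) is pseudo-rational. To obtain normality we apply (1) to blowups that may be nonreduced.

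\begin{lemma}\label{lem.normal}
Let $Y$ be Cohen--Macaulay of pure dimension $n\ge1$. If $\Tr_g$ is surjective for every modification $g$ of $Y$, then $Y$ is normal.
\end{lemma}
\begin{proof}
Every generic point of $Y$ specializes to a point of codimension one. By Serre's criterion, it therefore suffices to show that $R=\cO_{Y,y}$ is regular for each point $y$ of codimension one. Let $\mathfrak m$ be the maximal ideal of $R$, and let $\omega=\omega_{Y,y}$, a canonical module for $R$.

Let $g:Y'\to Y$ be the blowup of the reduced closure of $y$. It is a modification. Its base change to $R$ is the blowup of $\mathfrak m$, which is proper with finite fibres because $\dim R=1$. So it is $\Spec\,R'$ for a finite $R$-algebra $R'$. The map $R\to R'$ is an isomorphism away from $\mathfrak m$, and $R$ has depth one. Hence we have an exact sequence
$$0\to R\to R'\to Q\to0$$
with $Q$ of finite length. The ideal $\mathfrak mR'$ is invertible, so $R'$ has no $\mathfrak m$-torsion. Thus $R'$ is a maximal Cohen--Macaulay $R$-module and $\Ext^1_R(R',\omega)=0$. We get an exact sequence
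$$\Hom_R(R',\omega)\to\omega\to\Ext^1_R(Q,\omega)\to0,$$
whose first map is the stalk of $\Tr_g$ at $y$. Hence $\Ext^1_R(Q,\omega)=0$. By local duality this module has the same length as $Q$, so $R=R'$. Then $\mathfrak m$ is invertible, and $R$ is a discrete valuation ring.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.embedding}]
By the projection formula, $f^*$ is fully faithful on $\Perf(X)$. By Lemma \ref{lem.pullback} we may replace $K$ by $(\id\times f)^*K$ and assume that $X=W$. In particular $K\in\cK(Y)$.

Let $\Psi$ be the right adjoint of $\Phi_K$. By Lemma \ref{lem.adjoint}, it preserves colimits and $\Psi\Phi_K$ has kernel $K^\vee\star K$. Since $\Phi_K$ is fully faithful on $\Perf(Y)$, the unit $\id\to\Psi\Phi_K$ is an isomorphism on $\Perf(Y)$, and hence on all of $D_\qc(Y)$. Uniqueness of kernels gives
$$K^\vee\star K\simeq\Delta_*\cO_Y.$$
So $\rho_K$ is surjective by Proposition \ref{prop.surjective}. If $g$ is a modification of an open subscheme $V\subset Y$, then Proposition \ref{prop.lift}, applied to $K|_{V\times W}$, shows that $\Tr_g$ is surjective. This proves (1).

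If $n\ge1$, then (2) follows from (1), Lemma \ref{lem.normal} and Proposition \ref{prop.kempf}. If $n=0$, then $W$ is a finite disjoint union of spectra of fields. The commutative ring $\Gamma(Y,\cO_Y)\simeq\mathrm{End}(\Phi_K(\cO_Y))$ is then semisimple, so it is a product of fields.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro.embedding}]
For (1)$\Rightarrow$(2), pull back along a projective resolution. The implication (2)$\Rightarrow$(3) is trivial. For (3)$\Rightarrow$(1), Proposition \ref{prop.LO} provides a proper kernel. We apply Theorem \ref{thm.embedding} to it, with $f$ a resolution of $X$.
\end{proof}

\begin{remark}
Part (1) of Theorem \ref{thm.embedding} does not require $Y$ to be Cohen--Macaulay. For a normal complex variety $Y$, it says that $n$-forms on the smooth locus extend to a resolution, locally on $Y$. By a theorem of Kebekus and Schnell \cite[Theorem 1.4]{KS}, the same then holds for forms of every degree.
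\end{remark}

\subsection{Derived invariance}

\begin{theorem}\label{thm.invariance}
Let $k$ have characteristic zero, and let $X$ be a scheme of pure dimension $n$ with rational singularities. Let $K$ be a proper kernel on $Y\times X$ such that $\Phi_K:\Perf(Y)\to\Perf(X)$ is an equivalence. Then $Y$ has pure dimension $n$ and rational singularities. If $X$ is Gorenstein, then $Y$ has Gorenstein canonical singularities. If $\omega_X\simeq\cO_X$, then $\omega_Y\simeq\cO_Y$.
\end{theorem}
\begin{proof}
The functor $\Phi_K$ preserves colimits and is an equivalence on compact objects, so it is an equivalence $D_\qc(Y)\simeq D_\qc(X)$. By Proposition \ref{prop.kempf}, $X$ is Cohen--Macaulay. By Proposition \ref{prop.depth}, $Y$ is Cohen--Macaulay of pure dimension $n$. Theorem \ref{thm.embedding}, with $f$ a resolution of $X$, now shows that $Y$ has rational singularities.

If $X$ is Gorenstein, so is $Y$ by Proposition \ref{prop.depth}. A Gorenstein singularity is rational if and only if it is canonical \cite[Corollary 5.24]{KM}. Finally, if $\omega_X\simeq\cO_X$, applying $q_*$ to \eqref{eq.serre} gives $\Phi_K(\omega_Y)\simeq\Phi_K(\cO_Y)$, so $\omega_Y\simeq\cO_Y$.
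\end{proof}

\begin{proof}[Proof of Theorem \ref{intro.invariance}]
On a projective scheme, an object $P$ of $D^b_\coh$ is perfect if and only if, for each $E\in D^b_\coh$, only finitely many of the groups $\Hom(P,E[i])$ are nonzero \cite[Proposition 1.11]{Orl06}. So in both cases we have an equivalence $\Perf(Y)\simeq\Perf(X)$. By Proposition \ref{prop.LO} there is a proper kernel $K$ such that $\Phi_K$ is fully faithful and agrees with this equivalence on objects. Then $\Phi_K$ is itself an equivalence, and Theorem \ref{thm.invariance} applies.
\end{proof}

\subsection{Normality is not a derived invariant}
Let $k$ have characteristic zero. On $\PP^3$, with coordinates $(a:b:c:d)$, consider the map
$$\varphi=\begin{pmatrix}a&b\\ b^2-c^2&a^2\end{pmatrix}:\cO^{\oplus2}\to\cO(1)\oplus\cO(2).$$
Its determinant $a^3-b^3+bc^2$ defines the cone $Z$ over a smooth plane cubic. The map $\varphi$ vanishes at the vertex $o$ and has rank one on $Z^\circ=Z\setminus\{o\}$.

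In the $\PP^1$-bundle of lines $v$ in the source of $\varphi$, let $X$ be the subscheme $\varphi v=0$, with tautological line bundle $\cO_X(-1)$. In the $\PP^1$-bundle of rank one quotients $w$ of the target, let $Y$ be the subscheme $w\varphi=0$, with tautological quotient $\cO_Y(1)$. We write $\pi$ for both projections to $\PP^3$.

\begin{proposition}\label{prop.normality}
The schemes $X$ and $Y$ are integral projective local complete intersection surfaces. The surface $Y$ is normal, the surface $X$ is not, and $\Perf(X)\simeq\Perf(Y)$.
\end{proposition}
\begin{proof}
Over $\PP^3\setminus\{o\}$, both schemes map isomorphically onto the smooth surface $Z^\circ$. Over $o$, both have fibre $\PP^1$. So they have dimension two, and each is locally cut out by two equations in a smooth fourfold. They are therefore local complete intersections of pure dimension two in which $Z^\circ$ is dense. In particular they are integral.

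Over the chart $d=1$, the equations are
\begin{align*}
X:&\quad av_1+bv_2=(b^2-c^2)v_1+a^2v_2=0,\\
Y:&\quad aw_1+(b^2-c^2)w_2=bw_1+a^2w_2=0.
\end{align*}
The second equation of $X$ lies in $(a,b,c)^2$. So $X$ is singular along the whole curve $\pi^{-1}(o)$, and it is not normal. At points of $\pi^{-1}(o)$ with $w_1\ne0$, the equations of $Y$ have independent differentials $w_1\,da$ and $w_1\,db$. So $Y$ has at most one singular point, and it is normal by Serre's criterion.

For the equivalence we use the tilting argument of Van den Bergh \cite{VdB}. Let $T$ be $X$ or $Y$. Locally over $\PP^3$, there is a Koszul resolution on the ambient $\PP^1$-bundle,
$$0\to\cO(j-2)\to\cO(j-1)^{\oplus2}\to\cO(j)\to\cO_T(j)\to0.$$
For $j\in\{-1,0,1\}$, pushing it forward shows that $\pi_*\cO_T(j)$ is locally the cone of a map of vector bundles on $\PP^3$. This map is an isomorphism outside $Z$, so it is injective. Hence $\pi_*\cO_T(j)$ is a sheaf of projective dimension at most one, and it has depth at least two at $o$.

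Put
$$E_X=\cO_X\oplus\cO_X(1),\qquad E_Y=\cO_Y\oplus\big(\cO_Y(-1)\otimes\pi^*\cO_{\PP^3}(3)\big).$$
By the previous paragraph, $\cA_T=\pi_*\uHom(E_T,E_T)$ is a sheaf of algebras in degree zero, of depth at least two at $o$. Over any affine open subset of $\PP^3$, the bundle $E_T$ is the restriction of a compact generator of the ambient $\PP^1$-bundle, so it is a compact generator. By Morita theory, $\pi_*\uHom(E_T,-)$ is an equivalence from $D_\qc(T)$ to the category of right $\cA_T$-modules in $D_\qc(\PP^3)$.

On $Z^\circ$ there is an exact sequence of vector bundles
$$0\to\cO_X(-1)\to\cO^{\oplus2}\xrightarrow{\varphi}\cO(1)\oplus\cO(2)\to\cO_Y(1)\to0.$$
Taking determinants gives $E_X|_{Z^\circ}\simeq E_Y|_{Z^\circ}$. So the algebras $\cA_X$ and $\cA_Y$ are isomorphic on $\PP^3\setminus\{o\}$. By the depth bound, each is the ordinary direct image of its restriction to this open set. Hence $\cA_X\simeq\cA_Y$ and $D_\qc(X)\simeq D_\qc(Y)$. Passing to compact objects finishes the proof.
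\end{proof}

\end{document}
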